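\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper]{geometry}

\newtheorem{te}{Theorem}[section]
\newtheorem{prop}[te]{Proposition}
\newtheorem{co}[te]{Corollary}
\newtheorem{lemma}[te]{Lemma}
\theoremstyle{definition}
\newtheorem{de}[te]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[te]{Remark}

\newcommand{\m}{^{-1}}
\newcommand{\grp}[1]{\langle #1\rangle}
\newcommand{\calc}{\mathcal{C}}
\newcommand{\calp}{\mathcal{P}}
\newcommand{\calq}{\mathcal{Q}}
\newcommand{\bbZ}{\mathbb{Z}}

\title{Simple products of two Tarski monsters}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a product of two subgroups satisfying both the maximal and the minimal condition need not satisfy either condition. In fact, every countable group embeds in a simple group with Kazhdan property (T) which is the product of two Tarski monsters. Apart from property (T), the same holds for any two finitely generated factors without mixed identities.
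\end{abstract}

\section{Introduction}

A group $G$ is the \emph{product} of two subgroups $A$ and $B$ if $G=AB$. The product is \emph{exact} if moreover $A\cap B=\{1\}$, which amounts to saying that $A$ acts sharply transitively on $G/B$. A group satisfies \emph{max} (respectively \emph{min}) if it has no infinite strictly increasing (respectively decreasing) chain of subgroups. Both conditions are stable under extensions, so they pass from $A$ and $B$ to $AB$ when one factor is normal.

Products often inherit properties from their factors without any normality assumption. It\^o proved that a product of two abelian groups is metabelian \cite{Ito}. Amberg showed that a product of two groups with max or min satisfies the corresponding condition for chains of \emph{normal} subgroups (see \cite[Chapter~1]{AFG}). A \emph{soluble} product of two groups with max satisfies max, by a theorem of Lennox and Roseblade \cite{LR} and of Zaitsev \cite{Zai}. The analogous statements for min and for finite Pr\"ufer rank also hold in soluble groups (see \cite[Chapters 3 and 4]{AFG}).

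This leaves the general question: if $A$ and $B$ satisfy max, or min, does $G=AB$ satisfy the same condition? It goes back at least to the 1970s (see \cite{Am} and the monograph \cite{AFG}), and to our knowledge it has remained open for both conditions. The closest negative result we know is Suchkov's example of a non-periodic product of two locally finite groups \cite{Su}, but its factors satisfy neither chain condition.

We show that both answers are negative. For a prime $p$, we call \emph{Tarski $p$-monster} an infinite non-abelian $p$-group whose proper subgroups are all finite and cyclic; no bound on their orders is required. Groups of this kind were first constructed by Ol'shanskii (see \cite{Ol91,Ol93}). Such a group is generated by any two non-commuting elements, has Pr\"ufer rank 2, and satisfies max and min.

\begin{te}\label{thm_simple}
Let $p$ be an odd prime. Every countable group embeds in a finitely generated simple group with property (T) which is the exact product of two Tarski $p$-monsters.
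\end{te}

Embedding a free group of rank 2 gives the following.

\begin{co}
There is a group $G=AB$ in which $A$ and $B$ satisfy max and min and have Pr\"ufer rank 2, while $G$ satisfies neither max nor min and has infinite Pr\"ufer rank.
\end{co}

Elements of infinite order are not the cause of this failure.

\begin{te}\label{thm_periodic}
For every odd prime $p$, there is a $p$-group which is the exact product of two Tarski $p$-monsters and contains an infinite elementary abelian subgroup. In particular, it satisfies neither max nor min.
\end{te}

Only one feature of the monsters is used to build these products. A group $A$ is \emph{mixed identity free} if for every non-trivial $w\in A*\grp{t}$ there is $a\in A$ with $w(a)\neq 1$, where $w\mapsto w(a)$ is the retraction onto $A$ sending $t$ to $a$.

\begin{te}\label{thm_main}
Let $A_1,\dots,A_m$, with $m\geq 2$, be finitely generated mixed identity free groups, and let $C$ be a countable group. There is a group $G$ containing $A_1,\dots,A_m$ and $C$, in which every $A_i$ is malnormal, and which is the exact product of $A_i$ and $A_j$ for all $i\neq j$. Moreover:
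\begin{enumerate}
\item one can choose $G$ simple;
\item alternatively, if $p$ is an odd prime and $A_1,\dots,A_m,C$ are finitely generated $p$-groups, one can choose $G$ to be a $p$-group.
\end{enumerate}
\end{te}

The case $m=3$ shows that the chain conditions are not inherited by triple factorizations $G=A_1A_2=A_2A_3=A_1A_3$ either. One can also take free factors. Exact products of two free groups occur among lattices in products of trees \cite{BM}; those are finitely presented, whereas ours can contain groups that are not recursively presented.

\begin{co}
Every countable group embeds in a simple group which is the exact product of two free groups of rank 2.
\end{co}

\begin{rem}
It\^o's theorem shows that some hypothesis on the factors is needed in Theorem~\ref{thm_main}. Our method does not apply to factors satisfying a law. It says nothing about products of two Chernikov groups, or of two groups of finite exponent.
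\end{rem}

The proof adapts the strategy by which Andr\'e and Guirardel \cite{AG}, building on \cite{RT} and \cite{Osi10}, obtained finitely generated sharply 2-transitive groups. They work in a class of relatively hyperbolic groups in which the desired action is already sharp but not yet transitive. They repair one failure of transitivity with a stable letter, absorb this letter into a prescribed subgroup in a quotient that stays in the class, and pass to a direct limit. Here a failure of transitivity is an element $g\notin AB$, and we repair it by writing $g=t\cdot(t\m g)$. The new difficulty is that $t$ must be absorbed into $A$ and $t\m g$ into $B$ at the same time. We show that $\grp{A,t}$ and $\grp{B,t\m g}$ are peripheral subgroups of $G*\grp{t}$, and we retract them onto $A$ and $B$ by one Dehn filling. Adjoining a generic element to enlarge a point stabilizer is an idea also found in \cite{HO}.

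\section{Mixed identities and relative hyperbolicity}

\subsection{Two lemmas on the factors}

Hull and Osin proved that a non-elementary hyperbolic group with no non-trivial finite normal subgroup is mixed identity free \cite[Corollary 1.7]{HO}. The next lemma is also known (see \cite[Section 5]{HO}).

\begin{lemma}\label{lem_mif}
Let $A$ be mixed identity free, and let $F$ be a finite set of non-trivial elements of $A*\grp{t}$. There is $a\in A$ such that $w(a)\neq 1$ for all $w\in F$.
\end{lemma}

\begin{proof}
The group $A$ is non-trivial, so every non-trivial normal subgroup of $A*\grp{t}$ has trivial centralizer. Any two non-trivial normal subgroups $M,N$ therefore satisfy $M\cap N\supset[M,N]\neq\{1\}$. Hence some $w_0\neq 1$ lies in the normal closure of every $w\in F$. Any $a$ with $w_0(a)\neq 1$ works.
\end{proof}

\begin{lemma}\label{lem_T}
A product $G=AB$ of two countable groups with property (T) has property (T).
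\end{lemma}

\begin{proof}
A countable group has property (T) if and only if all its affine isometric actions on real Hilbert spaces have bounded orbits \cite[Chapter 2]{BHV}. For such an action of $G$, we have $\|abx-x\|\leq\|bx-x\|+\|ax-x\|$, which is bounded over $a\in A$ and $b\in B$.
\end{proof}

\subsection{Peripheral subgroups}

Let $\calp=(P_1,\dots,P_r)$ be a finite, possibly empty, family of subgroups of $G$. It is \emph{malnormal} if $P_i\cap xP_jx\m=\{1\}$ unless $i=j$ and $x\in P_i$. An element is \emph{parabolic} if it is trivial or conjugate into a member of $\calp$.

Assume for the rest of this section that $G$ is finitely generated and hyperbolic relative to $\calp$. We use the following standard facts \cite{Osi06}. The members of $\calp$ are finitely generated and undistorted, and $P_i\cap xP_jx\m$ is finite unless $i=j$ and $x\in P_i$. Finite subgroups can be added to or removed from $\calp$ without affecting relative hyperbolicity. The free product of $G$ with a free group of finite rank is again hyperbolic relative to $\calp$.

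Undistorted subgroups are relatively quasiconvex \cite[Theorem 1.5]{Hr}, so the following is a special case of a theorem of Yang.

\begin{te}[{\cite[Theorem 1.1]{Ya}}]\label{thm_yang}
Let $\calq$ be a finite malnormal family of finitely generated undistorted subgroups of $G$, such that each member of $\calp$ is contained in a member of $\calq$. Then $G$ is hyperbolic relative to $\calq$.
\end{te}

\begin{te}[{\cite[Theorems 2.1 and 2.5]{Osi10}, see also \cite{Da}}]\label{thm_E}
Let $u\in G$ be non-parabolic of infinite order, and let
\[E(u)=\{x\in G \mid xu^nx\m=u^{\pm n}\text{ for some } n\geq 1\}.\]
\begin{enumerate}
\item The group $E(u)$ is virtually cyclic, and $G$ is hyperbolic relative to $\calp\cup\{E(u)\}$.
\item The HNN extension of $G$ defined by an embedding of $E(u)$ into a member of $\calp$ is hyperbolic relative to $\calp$.
\end{enumerate}
\end{te}

\subsection{Dehn fillings}

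\begin{te}\label{thm_filling}
For every finite set $S\subset G$, there is a finite set $F\subset G\setminus\{1\}$ with the following property. Let $N_i$ be a normal subgroup of $P_i$ disjoint from $F$, for $1\leq i\leq r$, and let $\pi:G\to\bar G$ be the quotient by the normal closure of $N_1\cup\dots\cup N_r$. Then:
\begin{enumerate}
\item $\pi$ is injective on $S$, $\ker\pi\cap P_i=N_i$ for all $i$, and $\bar G$ is hyperbolic relative to $\pi(\calp)$;
\item if $\calp$ is malnormal, then so is $\pi(\calp)$;
\item every element of finite order of $\bar G$ is parabolic or is the image of an element of finite order of $G$.
\end{enumerate}
\end{te}

Assertion 1 is \cite[Theorem 1.1]{Osi07}; see also \cite{GM08}. Groves and Manning proved that long fillings preserve any bound on the orders of the finite intersections $P_i\cap xP_jx\m$ \cite[Proposition 3.4]{GM18}, and Assertion 2 is the case where this bound is 1. Assertion 3 follows from \cite[Lemma 4.3]{DG}.

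We allow $P_i$ and $P_i/N_i$ to be finite. For Assertions 2 and 3, this case reduces to that of infinite peripheral subgroups: amalgamate $P_i\times\bbZ$ to $G$ along $P_i$ for each $i$, fill by the same subgroups $N_i$, and retract onto $\bar G$.

\section{The classes $\calc$ and $\calc_p$}

\subsection{Definitions}

Throughout, $p$ denotes an odd prime.

\begin{de}
A pair $(G,\calp)$ belongs to the class $\calc$ if $G$ is finitely generated and hyperbolic relative to $\calp$, and $\calp$ is malnormal. It belongs to the subclass $\calc_p$ if, in addition, the members of $\calp$ are $p$-groups and every element of finite order of $G$ is parabolic.
\end{de}

For example, a free product of finitely many finitely generated groups, with the family of its factors, belongs to $\calc$. It belongs to $\calc_p$ if the factors are $p$-groups.

If $A$ and $B$ are distinct members of $\calp$, malnormality says that $A$ acts freely on $G/B$. Our aim is to make this action transitive.

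\subsection{Enlarging two peripheral subgroups}

The following proposition is the heart of the construction.

\begin{prop}\label{prop_enlarge}
Let $(G,\calp)$ belong to $\calc$, let $A,B$ be distinct members of $\calp$, and let $g\in G\setminus AB$. Put
\[G'=G*\grp{t},\qquad s=t\m g,\qquad A'=\grp{A,t},\qquad B'=\grp{B,s},\]
and put $P'=P$ for the other members $P$ of $\calp$. Then $A'=A*\grp{t}$, $B'=B*\grp{s}$, and $G'$ with the family $\calp'=(P')_{P\in\calp}$ belongs to $\calc$.
\end{prop}

\begin{proof}
We have $G'=G*\grp{t}=G*\grp{s}$. Normal forms for these two decompositions show that $A'=A*\grp{t}$, that $B'=B*\grp{s}$, and that $P'\cap G=P$ for all $P\in\calp$. Since the members of $\calp$ are undistorted in $G$, they also show that the members of $\calp'$ are undistorted in $G'$. As $G'$ is hyperbolic relative to $\calp$, Theorem~\ref{thm_yang} reduces the proposition to the malnormality of $\calp'$.

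Let $T$ be the Bass--Serre tree of $G'$, seen as an HNN extension of $G$ over the trivial group. Its vertex set is $G'/G$, and for each $y\in G'$ it has an oriented edge $e_y$ from $yG$ to $ytG$. The action of $G'$ preserves orientation and is free on edges. Let $v$ be the vertex $G$. The edges leaving $v$ are the $e_y$ with $y\in G$, and the edges entering $v$ are the $e_{yt\m}$ with $y\in G$.

The edge $e_1$ joins $v$ to $tv$, and the edge $e_{t\m}$ joins $sv$ to $v$. Let $T_A$ be the union of the $A'$-translates of $e_1$, let $T_B$ be the union of the $B'$-translates of $e_{t\m}$, and let $T_P=\{v\}$ for the other members. Each $T_P$ is a $P'$-invariant subtree with vertex set $P'v$. The edges of $T_A$ are indexed by $A'$, and those of $T_B$ by $B't\m=B'g\m$.

To a coset $xP'$ we associate the subtree $xT_P$. If this subtree contains $v$, then the representative $x$ can be chosen in $G$. For $x,y\in G$, the equalities $A'\cap G=A$ and $B'\cap G=B$ give
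\[
\begin{array}{lcl@{\qquad\quad}lcl}
e_y\subset xT_A &\iff& y\in xA, & e_{yt\m}\subset xT_A &\iff& y\in xA,\\[2pt]
e_y\subset xT_B &\iff& y\in xBg\m, & e_{yt\m}\subset xT_B &\iff& y\in xB.
\end{array}
\]

We claim that the subtrees associated to two distinct cosets share at most one edge. Two distinct cosets of $A'$ give disjoint sets of edges, and so do two distinct cosets of $B'$. So suppose that $xT_A\cap x'T_B$ contains two edges. Being connected, it contains two adjacent edges. After a translation, these meet at $v$, and we may take $x,x'\in G$. Let $y,y'\in G$ be their parameters as above. In all cases $y\m y'\in A$.
\begin{itemize}
\item If both edges enter $v$, then $y\m y'\in A\cap B=\{1\}$, so the edges coincide.
\item If both edges leave $v$, then $y\m y'\in A\cap gBg\m=\{1\}$, so they coincide again.
\item If the first enters $v$ and the second leaves $v$, then $y\m y'\in A\cap Bg\m$, so $g\in AB$.
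\end{itemize}
Each case is a contradiction, and the claim follows.

Now let $xP'$ and $x'Q'$ be distinct cosets of members of $\calp'$, and let $f$ belong to $xP'x\m\cap x'Q'x'^{-1}$. Then $f$ preserves both $xT_P$ and $x'T_Q$. If these subtrees are disjoint, $f$ fixes the segment joining them. If they share an edge, $f$ fixes it by the claim. In both cases $f$ fixes an edge, so $f=1$. Otherwise they meet in a single vertex, which $f$ fixes. We may assume that this vertex is $v$ and that $x,x'\in G$. Then $f\in G$, so $f\in xPx\m\cap x'Qx'^{-1}$. The cosets $xP$ and $x'Q$ are distinct, so $f=1$ by malnormality of $\calp$.
\end{proof}

\subsection{HNN extensions}

The next proposition will give simplicity.

\begin{prop}\label{prop_hnn}
Let $(G,\calp)$ belong to $\calc$, and let $c$ be an element of infinite order in a member of $\calp$. Let $g,h\in G$ with $h\neq 1$. Then $G$ embeds in a group $G_1$ such that $(G_1,\calp)$ belongs to $\calc$, and in which $c$ is conjugate to the product of $g$ with three conjugates of $h$.
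\end{prop}

\begin{proof}
Let $G'$ be the free product of $G$ with the free group on $x,y,z$. Since $G$ is malnormal in $G'$, the pair $(G',\calp)$ belongs to $\calc$. Consider
\[u=g\cdot xhx\m\cdot yhy\m\cdot zhz\m .\]
View $G'$ as an HNN extension of $G$ with three stable letters and trivial edge groups. The element $u$ is cyclically reduced, so it has an axis in the Bass--Serre tree and is not parabolic. The labels along this axis repeat the sequence $x,x\m,y,y\m,z,z\m$. In the opposite direction one reads $z,z\m,y,y\m,x,x\m$, which is not a cyclic shift of it. So any element preserving the axis translates it by a multiple of 6. As edge stabilizers are trivial, $E(u)=\grp{u}$.

By Theorem~\ref{thm_E}, the group $G_1=\grp{G',t\mid tut\m=c}$ is hyperbolic relative to $\calp$. Suppose that $1\neq f\in P\cap kQk\m$, where $P,Q\in\calp$, $k\in G_1$, and $P\neq Q$ or $k\notin P$. Relative hyperbolicity forces $f$ to have finite order. The edge groups of the HNN extension $G_1$ are torsion-free, so $f$ fixes only one vertex of its Bass--Serre tree. Since it fixes the vertices $G'$ and $kG'$, we get $k\in G'$. This contradicts the malnormality of $\calp$ in $G'$.
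\end{proof}

\subsection{Making an element periodic}

\begin{prop}\label{prop_torsion}
Let $(G,\calp)$ belong to $\calc_p$, let $g\in G$, and let $S\subset G$ be finite. There are a pair $(\bar G,\bar\calp)$ in $\calc_p$ and an epimorphism $\eta:G\to\bar G$ such that:
\begin{enumerate}
\item $\eta$ is injective on $S$ and on each member of $\calp$;
\item $\bar\calp$ consists of $\eta(\calp)$ and at most one further member, which is finite cyclic;
\item $\eta(g)$ is parabolic.
\end{enumerate}
\end{prop}

\begin{proof}
We may assume that $g$ is not parabolic, so it has infinite order. Suppose that $f\in E(g)$ is non-trivial of finite order. Then $f$ lies in a conjugate $P$ of a member of $\calp$, and its order is odd, so it commutes with $g^n$ for some $n\geq 1$. Malnormality gives $g^n\in P$, which is impossible since $P$ is a $p$-group. Thus $E(g)$ is torsion-free, hence infinite cyclic, say $E(g)=\grp{u}$.

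The group $E(g)$ is malnormal by its definition, and it meets every periodic subgroup trivially. So $\calp\cup\{E(g)\}$ is malnormal, and $G$ is hyperbolic relative to this family by Theorem~\ref{thm_E}. Apply Theorem~\ref{thm_filling}, with the subgroup $\grp{u^{p^k}}$ of $E(g)$ for $k$ large and the trivial subgroup of every other member. Its three assertions show that the resulting pair belongs to $\calc_p$ and has the required properties.
\end{proof}

\section{A simple group with prescribed factors}

We obtain Theorem~\ref{thm_main} by repeated use of the following step.

\begin{prop}\label{prop_step}
Let $(G,\calp)$ belong to $\calc$, let $A,B$ be distinct members of $\calp$ that are mixed identity free, and let $g\in G$. There is a homomorphism $\eta:G\to\bar G$, injective on each member of $\calp$, such that $(\bar G,\eta(\calp))$ belongs to $\calc$ and $\eta(g)\in\eta(A)\eta(B)$. If $(G,\calp)$ belongs to $\calc_p$, then so does $(\bar G,\eta(\calp))$.
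\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm_main}, assuming Proposition~\ref{prop_step}]
We begin with the simple case. Every countable group embeds in a finitely generated one, so we may assume that $C$ is finitely generated and contains an element $c$ of infinite order. Let $G_0=A_1*\dots*A_m*C$ and $\calp=(A_1,\dots,A_m,C)$.

We build a sequence of homomorphisms $G_0\to G_1\to G_2\to\cdots$, each injective on the members of $\calp$. We identify these members with their images, and we keep $(G_n,\calp)$ in $\calc$. Each step is of one of two kinds.
\begin{itemize}
\item Given $g\in G_n$ and $i\neq j$, we use Proposition~\ref{prop_step} to send $g$ into $A_iA_j$.
\item Given $g,h\in G_n$, we apply Proposition~\ref{prop_hnn} to $g$ and $h$ if $h\neq 1$, and we do nothing if $h=1$.
\end{itemize}
All the groups $G_n$ are countable. By a diagonal enumeration, we can arrange that for every $n$, the image of every triple $(g,i,j)$ and of every pair $(g,h)$ from $G_n$ is treated at some later step. Let $G$ be the direct limit.

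An equality that holds in $G$ already holds in some $G_n$. Hence the members of $\calp$ embed in $G$ and form a malnormal family there. In particular $A_i\cap A_j=\{1\}$ for $i\neq j$, and the steps of the first kind give $G=A_iA_j$.

Let $N$ be a normal subgroup of $G$ containing an element $h\neq 1$. The steps of the second kind show that $c$ is conjugate to an element of $gN$, for every $g\in G$. Taking $g=1$ gives $c\in N$. It follows that $g\in N$ for every $g$, so $G$ is simple.

Now suppose that $A_1,\dots,A_m,C$ are finitely generated $p$-groups. Then their free product $G_0$, with the family of its factors, belongs to $\calc_p$. We run the same construction, but replace the steps of the second kind by applications of Proposition~\ref{prop_torsion} to single elements $g\in G_n$. The pairs stay in $\calc_p$, and the peripheral family only acquires finite cyclic members. As before, the limit contains $C$, each $A_i$ is malnormal in it, and it is the exact product of $A_i$ and $A_j$ for $i\neq j$. Every element eventually becomes parabolic, so the limit is a $p$-group.
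\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop_step}]
If $g\in AB$, take the identity. Otherwise, let $(G',\calp')$ be the pair given by Proposition~\ref{prop_enlarge}, so that
\[A'=A*\grp{t},\qquad B'=B*\grp{s},\qquad g=ts.\]
Let $F\subset G'\setminus\{1\}$ be the finite set that Theorem~\ref{thm_filling} provides for this pair. By Lemma~\ref{lem_mif}, there is $a\in A$ such that the kernel $N_A$ of the retraction $A'\to A$ sending $t$ to $a$ is disjoint from $F$. Likewise, there is $b\in B$ such that the kernel $N_B$ of the retraction $B'\to B$ sending $s$ to $b$ is disjoint from $F$.

Let $\pi:G'\to\bar G$ be the filling by $N_A$, $N_B$ and the trivial subgroups of the other members, and let $\eta$ be its restriction to $G$. By Assertion 1 of Theorem~\ref{thm_filling}, $\eta$ maps each $P\in\calp$ isomorphically onto $\pi(P')$. By Assertions 1 and 2, the pair $(\bar G,\eta(\calp))$ belongs to $\calc$. Moreover,
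\[\eta(g)=\pi(t)\pi(s)=\eta(a)\eta(b).\]

Finally, suppose that $(G,\calp)$ belongs to $\calc_p$. An element of finite order of $G'$ is conjugate into $G$, hence is parabolic. By Assertion 3, every element of finite order of $\bar G$ is parabolic, so $(\bar G,\eta(\calp))$ belongs to $\calc_p$.
\end{proof}

\section{Getting the chain conditions}

To apply Theorem~\ref{thm_main}, we need monsters that are mixed identity free. We follow Ol'shanskii's construction of monsters as limits of hyperbolic groups \cite{Ol93}, and we exclude one mixed identity at each step. Hull and Osin obtain mixed identity free groups with other exotic properties in a similar way \cite[Section 5]{HO}.

\subsection{Small cancellation over hyperbolic groups}

The following is due to Ol'shanskii \cite[Theorems 1 and 2]{Ol93}. In this form, it is the case of a finite subset in \cite[Theorem 1]{Mi}, combined with \cite[Lemma 1.1]{Mi}.

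\begin{te}\label{thm_sc}
Let $H$ be a hyperbolic group, let $S\subset H$ be finite, and let $K$ be a non-elementary subgroup of $H$ that normalizes no non-trivial finite subgroup of $H$. There is an epimorphism $\eta$ from $H$ onto a non-elementary hyperbolic group $\bar H$ such that:
\begin{enumerate}
\item $\eta$ is injective on $S$, and $\eta(K)=\bar H$;
\item two elements of $S$ with conjugate images are conjugate in $H$;
\item for $f\in S$, the centralizer of $\eta(f)$ is the image of the centralizer of $f$;
\item every element of finite order of $\bar H$ is the image of an element of finite order of $H$.
\end{enumerate}
\end{te}

\subsection{Construction}

\begin{te}\label{thm_monster}
For every odd prime $p$, there is a Tarski $p$-monster which is mixed identity free and has property (T).
\end{te}

\begin{proof}[Proof of Theorems~\ref{thm_simple} and~\ref{thm_periodic}]
Let $A$ be given by Theorem~\ref{thm_monster}, and apply Theorem~\ref{thm_main} to two copies of $A$. In case 1, the product is simple and contains the prescribed countable group. It is finitely generated because $A$ is, and it has property (T) by Lemma~\ref{lem_T}. This proves Theorem~\ref{thm_simple}. For Theorem~\ref{thm_periodic}, use case 2 with $C$ the restricted wreath product $(\bbZ/p\bbZ)\wr A$. This is a finitely generated $p$-group whose base group is infinite and elementary abelian.
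\end{proof}

Say that $(H,\calp)$ is \emph{good} if it belongs to $\calc_p$, the members of $\calp$ are finite cyclic, and $H$ is non-abelian. In a good pair, $H$ is hyperbolic. By malnormality, the centralizer of a non-trivial element of finite order is the conjugate of a member of $\calp$ that contains it.

\begin{lemma}\label{lem_good}
Let $(H,\calp)$ be good. Then non-trivial finite subgroups of $H$ have finite normalizers, virtually cyclic subgroups of $H$ are cyclic, and $H$ is mixed identity free.
\end{lemma}

\begin{proof}
A non-trivial finite subgroup is a $p$-group, so it centralizes one of its non-trivial elements. It is therefore cyclic. Its centralizer is finite, and hence so is its normalizer. An infinite virtually cyclic subgroup has a finite normal subgroup with infinite cyclic or infinite dihedral quotient. This finite subgroup must be trivial, and $H$ has no involution, so the subgroup is cyclic. In particular $H$ is non-elementary and has no non-trivial finite normal subgroup. It is mixed identity free by \cite[Corollary 1.7]{HO}.
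\end{proof}

\begin{prop}\label{prop_good}
Let $(H,\calp)$ be good, let $S\subset H$ be finite, and let $g,h\in H$. There are a good pair $(\bar H,\bar\calp)$ and an epimorphism $\eta:H\to\bar H$, injective on $S$ and mapping each member of $\calp$ isomorphically onto a member of $\bar\calp$, such that $\eta(g)$ is parabolic and $\grp{\eta(g),\eta(h)}$ is cyclic or equal to $\bar H$.
\end{prop}

\begin{proof}
We may assume that $S$ contains 1 and a non-trivial commutator, so that the quotients below are non-abelian. After applying Proposition~\ref{prop_torsion}, we may also assume that $g$ is parabolic. If $K=\grp{g,h}$ is cyclic, we are done. Otherwise, by Lemma~\ref{lem_good}, $K$ is non-elementary and normalizes no non-trivial finite subgroup. Add all elements of the members of $\calp$ to $S$, and let $\eta:H\to\bar H$ be given by Theorem~\ref{thm_sc}.

We check that $(\bar H,\eta(\calp))$ is good. The group $\bar H$ is hyperbolic, hence hyperbolic relative to the finite groups of $\eta(\calp)$. Its elements of finite order are parabolic by Assertion 4. Suppose that $x\eta(f)x\m=\eta(f')$, where $f\in P$ and $f'\in Q$ are non-trivial and $P,Q\in\calp$. By Assertion 2, $f$ and $f'$ are conjugate in $H$. Since $\calp$ is malnormal and $P$ is abelian, $P=Q$ and $f=f'$. Assertion 3 then gives $x\in\eta(P)$. So $\eta(\calp)$ is malnormal.
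\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_monster}]
Let $H_0$ be a torsion-free cocompact lattice in $\mathrm{Sp}(2,1)$. It is a non-abelian hyperbolic group with property (T), so it forms a good pair with the empty family. Enumerate the pairs of elements of $H_0$ as $(g_n,h_n)_{n\geq 0}$, and the elements of $H_0*\grp{t}$ as $(w_n)_{n\geq 0}$.

We construct good pairs $(H_n,\calp_n)$, epimorphisms $H_n\to H_{n+1}$, and finite sets $S_n\subset H_n\setminus\{1\}$, starting with $S_0=\emptyset$. At step $n$, if the image of $w_n$ in $H_n*\grp{t}$ is non-trivial, Lemma~\ref{lem_good} gives $a_n\in H_n$ with $w_n(a_n)\neq 1$, and we add $w_n(a_n)$ to $S_n$. We then apply Proposition~\ref{prop_good} to $S_n\cup\{1\}$ and to the images of $g_n$ and $h_n$. This defines $(H_{n+1},\calp_{n+1})$, and we let $S_{n+1}$ be the image of $S_n$.

Let $A$ be the direct limit. It has property (T) as a quotient of $H_0$, and it is a $p$-group because every element eventually becomes parabolic. A non-trivial element of $A*\grp{t}$ is the image of some $w_n$, and the image of $w_n$ in $H_n*\grp{t}$ is then non-trivial. The element $w_n(a_n)$ survives in $A$. So $A$ is mixed identity free, and in particular infinite and non-abelian.

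Let $f\in A\setminus\{1\}$. For some $n$, it has a preimage $f_n\in H_n$ lying in a conjugate $M$ of a member of $\calp_n$. For all $k\geq n$, the centralizer of the image of $f_n$ in $H_k$ is the image of $M$. Hence the centralizer of $f$ in $A$ is the image of $M$, which is finite and cyclic.

Any two elements of $A$ generate a cyclic group or the whole of $A$. A non-trivial proper subgroup of $A$ is therefore abelian, so it lies in the centralizer of a non-trivial element. Thus it is finite and cyclic, and $A$ is a Tarski $p$-monster.
\end{proof}

\end{document}
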